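# Cubic polynomials represented by the norm form of an arbitrary number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\in\mathbb Q[t]$ be an irreducible cubic and let $K$ be any number field. We prove that the Brauer–Manin obstruction is the only obstruction to the Hasse principle and to weak approximation on the smooth proper models of
$$N_{K/\mathbb Q}(\mathbf x)=P(t).$$
More generally, we prove the fibration theorem for rationally connected fibrations over $\mathbb P^1_{\mathbb Q}$ whose non-split fibres lie over a cubic point and a rational point, whatever their splitting fields. The proof uses an expansion property of a graph built from the action of $\mathrm{GL}_2$ of the cubic field.

**Contents.** 1. Introduction and results. 2. Background. 3. Reduction of the problem. 4. Proof of Propositions 3.4–3.6 and of Theorem 1.1. 5. Geometric interpretation.

## 1. Introduction and results

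Let $\theta$ be an algebraic integer of degree $3$. Put $L=\mathbb Q(\theta)$, $\mathfrak o=\mathbb Z[\theta]$, $N=N_{L/\mathbb Q}$ and $F(x,y)=N(x-\theta y)$. Let $E$ be a non-zero étale $L$-algebra, let $K$ be a non-zero étale $\mathbb Q$-algebra, and let $\rho\in L^\times$, $\rho'\in\mathbb Q^\times$. We study the system
$$x-\theta y=\rho\,N_{E/L}(z),\qquad y=\rho'\,N_{K/\mathbb Q}(z'). \tag{1.1}$$
We fix a finite set $S$ of places of $\mathbb Q$ and make two hypotheses.

**(H1)** $S$ contains $\infty$, the primes up to $11$, and the primes dividing the discriminants of $\mathfrak o$, $E$ and $K$. Both $\rho$ and $\rho'$ are $S$-units.

**(H2)** For each $v\in S$ we are given a solution $(x_v,y_v,z_v,z'_v)$ of (1.1) over $\mathbb Q_v$, with $z_v,z'_v$ invertible.

**Theorem 1.1.** *Under* (H1) *and* (H2), *the system* (1.1) *has a solution in $S$-integers such that:*

1. *it is arbitrarily close to the given solution at each prime of $S$;*
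2. *$x/y$ is arbitrarily close to $x_\infty/y_\infty$, and $z,z'$ lie in the same connected components of $(E\otimes\mathbb R)^\times$, $(K\otimes\mathbb R)^\times$ as $z_\infty,z'_\infty$;*
3. *neither $y$ nor $F(x,y)$ is divisible by the square of a prime outside $S$.*

In Section 5 we deduce two results on rational points.

**Theorem 1.2.** *Let $P\in\mathbb Q[t]$ be an irreducible cubic, let $K$ be a number field, and let $V$ be a smooth proper model of $N_{K/\mathbb Q}(\mathbf x)=P(t)$. Then $V(\mathbb Q)$ is dense in the Brauer–Manin set $V(\mathbf A_{\mathbb Q})^{\rm Br}$.*

**Theorem 1.3.** *Let $V$ be a smooth, proper, irreducible variety over $\mathbb Q$, with a dominant morphism to $\mathbb P^1$ whose geometric generic fibre is rationally connected. Suppose that the fibres are split, except possibly over one closed point of degree $3$ and one rational point. If $V_c(\mathbb Q)$ is dense in $V_c(\mathbf A_{\mathbb Q})^{\rm Br}$ for all but finitely many $c\in\mathbb P^1(\mathbb Q)$, then $V(\mathbb Q)$ is dense in $V(\mathbf A_{\mathbb Q})^{\rm Br}$.*

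**Remark 1.4.** Lartaux [La] counts the ideals of a cyclic cubic field whose norm is a value of a binary cubic form. For a cubic field, the denominator $y^3$ of $P(x/y)$ is automatically a norm. In general it is not, which is the reason for the second equation of (1.1). The problem thus concerns the quartic form $yF(x,y)$. We prove existence and approximation, but no asymptotic formula.

Theorem 1.2 is a case of Colliot-Thélène's conjecture. It was known for quadratic $K$ [CSS] and for cubic $K$ [CS]. Irving [I] and Shute [Sh] obtained the Hasse principle by sieve methods under restrictive hypotheses on $K$. Arbitrary fields $K$ had been treated for quadratic $P$ [BH, DSW] and for $P$ with only rational roots [BM].

The analogue of Theorem 1.3 is known when the non-split locus consists of rational points [HW, Ma], has degree at most $2$ [HWW], or falls under certain cases of degree $3$ [BS, HWW]. Achenjang and Woo [AW] allow rational points and one imaginary quadratic point, under conditions on the fibres.

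We attach weights that detect norms to the vertices of a bipartite graph whose edges parametrise factorisations of $x-\theta y$. If (1.1) has no suitable solution, the expansion of the graph forces a large family of these weights, with their local models subtracted, to correlate with a single function. An orthogonality estimate excludes this.

Several ideas come from earlier work. Heath-Brown [HB] treats factorisations of $x-\theta y$ as orthogonality relations. Norm weights are compared with local models in [BH]. Vertices carrying lists of primes occur in the weighted dilation graphs which, to our knowledge, are due to OpenAI; see [W, §7]. The passage from small-set expansion to a bound for the trace follows Arora, Barak and Steurer [ABS].

As an example, $t^3+t+1$ takes the value $1$. The Brauer–Manin set in Theorem 1.2 is open, so for every number field $K$ there are infinitely many $t\in\mathbb Q$ such that $t^3+t+1$ is a norm from $K$.

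## 2. Background

An integer $j$ tends to infinity. We put
$$s=\lfloor(\log j)^2\rfloor,\quad Z=e^s,\quad R=Z^s,\quad M=Z^j,\quad Q_k=\exp(j^k),\quad X=Q_{40}.$$
Each of $j,Z,R,M,Q_2,Q_3,\dots$ eventually exceeds any fixed power of its predecessor. Implied constants may depend on the fixed data. The letter $\kappa$ denotes a small positive constant, not always the same.

For $a\in L\otimes\mathbb R$, we write $|a|$ for the largest modulus of a conjugate. We say that $a$ has *size* $T$ if all its conjugates have modulus $\asymp T$. An integer is *$Q$-rough* if it has no prime factor $p\le Q$ outside $S$, and an element of $\mathfrak o$ is $Q$-rough if its norm is. Arithmetic functions vanish at non-integral arguments, and $\tau$ is the divisor function.

### 2.1. The cross product of a cubic field

Let $\sigma(a)$ be the coefficient of $\theta^2$ in $a$. The pairing $\sigma(ab)$ is unimodular on $\mathfrak o$. Put $a^\#=N(a)/a$, a quadratic polynomial in $a$ that preserves $\mathfrak o$. Define $a\times b$ by
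$$\sigma\big(c\,(a\times b)\big)=\det(a,b,c),$$
with the determinant taken in the basis $1,\theta,\theta^2$. This is the usual cross product, read in the dual basis.

We have $1\times\theta=1$ and $1\times\theta^2\in-\theta+\mathbb Z$, so $a\mapsto1\times a$ maps $\mathfrak o$ onto $\mathbb Z+\mathbb Z\theta$. Multiplication by $c$ has determinant $N(c)$. Hence, for $a,b,c\in\mathfrak o$,
$$(ca)\times(cb)=c^\#(a\times b),\qquad a\,(a\times b)=1\times(ba^\#)\in\mathbb Z-\theta\,\sigma(ba^\#). \tag{2.1}$$
Suppose that $\beta=c_1\times c_2\ne0$ and $c_i\beta=x_i-\theta y_i$. Then $N\beta=(c_1\beta)\times(c_2\beta)=x_2y_1-x_1y_2$, and therefore
$$\beta^\#=y_1c_2-y_2c_1. \tag{2.2}$$

### 2.2. Sieve and divisor estimates

The first lemma is Brun's pure sieve.

**Lemma 2.1.** *For $p\le Q$, let $\Omega_p\subset(\mathbb Z/p)^n$ have density $O(1/p)$, with $n$ fixed. Expand $\prod_p(1-1_{\Omega_p})$ and keep the terms involving at most $U$ primes. On any box with sides at least $Q^{4U}$, the error has mean square $\ll e^{-U}(\log Q)^{O(1)}$.*

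*Proof.* By Bonferroni's inequalities, the error is at most the sum of the products of $U+1$ distinct indicators. Its mean square is therefore $\ll\sum O(1)^{\omega(d)}/d$, over squarefree $d$ with $\omega(d)>U$ prime factors, all at most $Q$. Insert the factor $e^{\omega(d)-U}$ and complete the sum. ∎

**Lemma 2.2.** *Fix $k\ge1$ and a non-zero $G\in\mathbb Z[x_1,\dots,x_n]$. Let $\gamma$ be a non-singular integer matrix with entries at most $X$. Let $G^*(\mathbf x)$ be the part of $G(\gamma\mathbf x)$ prime to $\det\gamma$. Consider a box in $[-X^2,X^2]^n$, with sides at least $X^{1/2}$, on which $G(\gamma\mathbf x)\ne0$. Then $\tau(G^*)^k$ has mean at most $j^{O(1)}$ on this box.*

*Proof.* Use van der Corput's inequality $\tau(m)^k\ll\sum_{d\mid m,\,d\le m^\varepsilon}\tau(d)^{O_{k,\varepsilon}(1)}$ [Ld]. For $p\nmid\det\gamma$, the condition $p^i\mid G(\gamma\mathbf x)$ has density $\ll i^n\min(p^{-1},p^{-i/\deg G})$. The resulting Euler product is at most $(\log X)^{O(1)}$. ∎

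At most $O(\tau(m)^{O(1)})$ elements of $\mathfrak o$ of size $T\le X^4$ have norm $\pm m$. By Cauchy–Schwarz,
$$\#\{a\text{ of size }T:\ p^2\mid Na\text{ for some }p>Q\}\ll T^3Q^{-1/2}j^{O(1)}. \tag{2.3}$$

### 2.3. Weights supported on norms

Let $(k,\mathfrak o_k,E_0)$ be $(\mathbb Q,\mathbb Z,K)$ or $(L,\mathfrak o,E)$, and let $\varrho\in k$ be an $S$-unit. Call a subgroup of $\prod_{v\in S}(E_0\otimes\mathbb Q_v)^\times$ *standard* if it is the product of the identity component at $\infty$ and of compact open subgroups at the primes of $S$.

Let $\mathcal Z$ be a coset of a standard subgroup, and put $\mathcal V=\varrho N_{E_0/k}(\mathcal Z)$. Assume that its $p$-components lie in $\mathfrak o_k\otimes\mathbb Z_p$. Let $\mathcal N\subset\mathfrak o_k$ be the set of $\varrho N_{E_0/k}(z)$ with $z\in\mathcal Z$ an $S$-integer of $E_0$.

**Lemma 2.3.** *Let $Q_2\le Q\le Q_{10}$, and let $f^\sharp$ be the indicator of the $Q$-rough elements of $\mathfrak o_k\cap\mathcal V$. There is a function $f\ge0$, supported on $Q$-rough elements of $\mathcal N$ whose norm is squarefree outside $S$, with the following properties. Here $f^\flat=f-f^\sharp$ and $X^{1/2}\le T\le X^4$.*

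1. *$f(a)\le j^{O(1)}\tau(m)^{O(1)}$, where $m$ is the part of $N_{k/\mathbb Q}(a)$ prime to $S$.*
2. *Let $\Phi$ be bounded by $1$, $Q$-Lipschitz, and supported in a fixed compact subset of $(k\otimes\mathbb R)^\times$. For every class $a_0$ modulo $m\le Q$,*
$$\sum_{a\equiv a_0\ (m)}f^\flat(a)\Phi(a/T)\ll T^{[k:\mathbb Q]}Q^{-\kappa}.$$
3. *If $k=\mathbb Q$ and $\Phi\in C_c^\infty(\mathbb R^\times)$ is fixed, then $\sum_af^\flat(a)\Phi(a/T)e(a\psi)\ll TQ^{-\kappa}$ uniformly in $\psi\in\mathbb R$.*

*Proof.* Put $n=[E_0:k]$, and let $G^0$ be the identity component of $(k\otimes\mathbb R)^\times$. Choose a non-zero smooth $\Phi_0\ge0$ on $\mathcal Z_\infty$, invariant under $G^0$ and compactly supported modulo $G^0$. Let $f_0(a)=\gamma\sum_z\Phi_0(z)$, where $z\in\mathcal Z$ runs over the $S$-integers with $\varrho N_{E_0/k}(z)=a$ that are units at all $p\le Q$ outside $S$. The constant $\gamma$ is chosen below.

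At each place in $S$, and at each prime up to $Q$, the map $z\mapsto\varrho N_{E_0/k}(z)$ sends the relevant measure to a multiple of the uniform one:

- At $\infty$, the image of $\Phi_0(z)\,dz$ has constant density on $\mathcal V_\infty$. This follows from homogeneity, since $c\mapsto c^n$ maps $G^0$ onto itself.
- At $p\in S$, the map is a translate of a homomorphism of compact groups.
- At the other primes, it maps units onto units, because $E_0$ is unramified.

Split the $z$ into classes modulo $m$, apply Lemma 2.1 with $U=\lceil\log Q\rceil$, and count lattice points. All moduli are at most $Q_{20}^{O(1)}=T^{o(1)}$. The sum in (2), with $f_0$ in place of $f^\flat$, is then the product of its local densities, up to an error $O(\gamma T^{[k:\mathbb Q]}Q^{-1/3})$. The same calculation applies to $f^\sharp$. The two main terms agree for a choice of $\gamma\le j^{O(1)}$ that depends only on $Q$. This proves (2) for $f_0$.

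For given $a$ there are $\tau^{O(1)}$ choices of the ideal $(z)$, and $O(1)$ choices of $z$ for each. This proves (1) for $f_0$.

For (3), make the same sieve expansion and put $Y=Q^U$. On each line $z+\mathbb Z$, the norm is a monic polynomial of degree $n$. We use Weyl's inequality in the form [GT, Proposition 4.3]: if a polynomial phase has mean at least $\delta$ in modulus on an interval of length $T_0$, then its leading coefficient is within $\delta^{-O(1)}T_0^{-n}$ of a fraction with denominator at most $\delta^{-O(1)}$. Thus the sums for $f_0$ and $f^\sharp$ are both $O(TQ^{-\kappa})$, unless $\psi=b/m+O(Y^{O(1)}/T)$ with $(b,m)=1$ and $m\le Y^{O(1)}$.

In the remaining case we count lattice points as before. Let $m'$ be the part of $m$ composed of primes above $Q$. If $m'=1$, the main terms agree. If $m'>1$, the main term for $f^\sharp$ vanishes. That for $f_0$ contains a normalised complete sum modulo $m'$, which is $O(m'^{-\kappa})=O(Q^{-\kappa})$ by Weyl's inequality.

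Finally, obtain $f$ from $f_0$ by deleting the $a$ whose norm is not squarefree outside $S$. By (2.3), or its trivial analogue over $\mathbb Z$, and by Cauchy–Schwarz, this preserves (2) and (3). ∎

### 2.4. Matrices of given determinant

**Lemma 2.4.** *Let $m\le Y$, and let $q\nmid m$ be prime. Let $\Phi$ be a function on $\mathrm{SL}_2(\mathbb R)$ that is $Y$-Lipschitz and supported in $\|h\|\le Y$. Let $\Psi$ be a function on $\mathrm{GL}_2(\mathbb Z/m)$. If both are bounded by $1$, then, for a fixed Haar measure,*
$$\frac1q\sum_{\gamma\in M_2(\mathbb Z),\ \det\gamma=q}\Phi(\gamma/\sqrt q)\Psi(\gamma)=\int\Phi(h)\,dh\cdot\mathop{\mathbb E}_{\det\bar\gamma\equiv q}\Psi(\bar\gamma)+O(Y^{O(1)}q^{-\kappa}).$$

*Proof.* This is the equidistribution of Hecke points; compare [COU]. Sum $\Phi\Psi$ over $\mathrm{SL}_2(\mathbb Z)$ to obtain a function $\varphi$ on $\mathrm{SL}_2(\mathbb Z)\backslash(\mathrm{SL}_2(\mathbb R)\times\mathrm{GL}_2(\mathbb Z/m))$. The left side is $(1+1/q)T_q\varphi(1)$, where $T_q$ is the averaging Hecke operator.

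By the Gelbart–Jacquet bound, $T_q$ has norm at most $2q^{-1/4}$ on the orthogonal complement of the locally constant functions. This proves the estimate in $L^2$. Since $T_q$ commutes with right translations, $T_q\varphi$ is $Y^{O(1)}$-Lipschitz, and the estimate at $1$ follows. ∎

## 3. Reduction of the problem

### 3.1. Local conditions and auxiliary primes

Multiply $\rho,\rho'$ and all the $(x_v,y_v)$ by one positive rational $S$-unit, so that $(x_p,y_p)$ is a primitive vector of $\mathbb Z_p^2$ for each prime $p\in S$. Choose small standard subgroups $\mathcal U,\mathcal U'$ for $E,K$. Define $\mathcal V_i,\mathcal N_i$ $(i=1,2,3)$ as in §2.3, from the respective pairs
$$(\varrho,\mathcal Z)=(1,\mathcal U),\qquad(\rho,(z_v)\mathcal U),\qquad(\rho',(z'_v)\mathcal U').$$
We may assume that the $p$-components of $\mathcal V_1$ consist of units of $\mathfrak o\otimes\mathbb Z_p$, and that those of $\mathcal V_2$ consist of primitive vectors. Note that $\mathcal N_1\mathcal N_i\subset\mathcal N_i$ for $i=1,2$.

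Fix a small $\delta>0$. It suffices to find integers $\mathsf x,\mathsf y$ such that
$$\mathsf x-\theta\mathsf y\in\mathcal N_2,\quad\mathsf y\in\mathcal N_3,\quad\frac{\mathsf x}{\mathsf y}=\frac{x_\infty}{y_\infty}+O(\delta),\quad\mathsf y\text{ and }F(\mathsf x,\mathsf y)\text{ are squarefree outside }S. \tag{3.1}$$

Let $\tilde E\supset L$ be a Galois number field containing the factors of $E$ and $K$. Call a prime $q\notin S$ *admissible* if $q=N_{\tilde E/\mathbb Q}(\varpi)$ for a totally positive integer $\varpi$ that is congruent to $1$ modulo a fixed high power of each prime of $S$. By Chebotarev's theorem there are $\gg T/\log T$ admissible primes in $(T,2T]$ for large $T$.

For admissible $q$ we have $q\mathcal N_3\subset\mathcal N_3$ and $q\mathcal V_3=\mathcal V_3$. The element $\pi_q=N_{\tilde E/L}(\varpi)$ lies in $\mathcal N_1$ and has norm $q$. After multiplying $\varpi$ by a unit, we may suppose that $\pi_q$ has size $q^{1/3}$.

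Let $\mathcal P$ and $\mathcal P'$ be the sets of admissible primes in $(Z,2Z]$ and $(j^{1/4},2j^{1/4}]$ respectively. A *label* is an $s$-tuple of distinct primes of $\mathcal P$. The number of labels is $R^{1+o(1)}$, and so is the product of the primes in any label.

Let $s'\asymp(\log j)^3$ be the least integer with $j^{s'/4}\ge R^2$. Let $\mathcal D$ be the set of products of $s'$ distinct primes of $\mathcal P'$. Since $s'\log s'=o(\log R)$,
$$\ell'=R^{2+o(1)}\quad(\ell'\in\mathcal D),\qquad\sum_{\ell'\in\mathcal D}\frac1{\ell'}=R^{-o(1)},\qquad\sum_{q\in\mathcal P\cup\mathcal P'}\frac1q=o(1). \tag{3.2}$$

### 3.2. Factorisations of small height

Put $H=R^{10}$. Choose $c^0\in L\otimes\mathbb R$ with $1\times c^0=x_\infty-\theta y_\infty$. Let $\mathcal C_0$ be the set of $\mathbf c=(c_1,c_2)\in\mathfrak o^2$ within $\delta H$ of $(H,Hc^0)$.

For $\mathbf c\in\mathcal C_0$ and coprime integers $(a,b)$ within $\delta R$ of $(R,0)$, write
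$$\alpha=ac_1+bc_2,\qquad\beta=c_1\times c_2,\qquad\alpha\beta=x-\theta y.$$
We call $(\mathbf c,a,b)$ a *flag*, of *slope* $t=x/y$, if the following conditions hold:

- $N\alpha$ is prime;
- $y=y_0\ell\ell'$, where $\ell$ is the product of a label and $\ell'\in\mathcal D$;
- no prime of $\mathcal P\cup\mathcal P'$ divides $y_0N\beta$.

Choose $a',b'=O(R)$ with $ab'-a'b=1$, and put $c'=a'c_1+b'c_2$. Then $\beta=\alpha\times c'$ and $y=\sigma(c'\alpha^\#)$. Also $N\alpha\asymp R^3H^3$ and $|y|\asymp RH^3$.

**Lemma 3.1.** *There is an integer $D=R^{1+o(1)}$ such that, for each $\ell$, at least $|\mathcal C_0|/j$ pairs $\mathbf c$ belong to $D$ or more flags with that value of $\ell$. Moreover, at most $R^{o(1)}$ flags have given $(\alpha,y_0,\ell)$, and $O(1)$ flags have given $(\alpha,y_0,t)$.*

*Proof.* Let $n(\mathbf c)$ count the flags with given $\mathbf c$ and $\ell$, and put $\mu=R^2\ell^{-1}\sum_{\ell'\in\mathcal D}1/\ell'=R^{1+o(1)}$.

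Fix $a,b,\ell'$, and use $(\alpha,c')$ as coordinates for $\mathbf c$. By Hecke's theorem on primes in regions, there are $\gg(RH)^3/\log R$ elements $\alpha$ of prime norm for which $c'$ may range over a box of side $\gg H/R$. By (2.1), $(x,y)$ is then equidistributed modulo $(\ell\ell')^2q$ for each $q\in\mathcal P\cup\mathcal P'$. The conditions at the primes dividing $\ell\ell'$ have density $\gg1/(\ell\ell')$, and each other $q$ removes a proportion $O(1/q)$. By (3.2),
$$\mathbb E\,n(\mathbf c)\gg\mu/\log R.$$

Now consider two flags with the same $\mathbf c,\ell$, and with data $(a,b,\ell')$ and $(a'',b'',\ell'')$. The linear map $(a,b)\mapsto(x,y)$ has determinant $\pm N\beta$. Hence $m=\ell\gcd(\ell',\ell'')$ divides $ab''-a''b$, which leaves $O(1+R^2/m)$ choices of $(a'',b'')$. For fixed $(a,b)$, the condition $q\mid y$ has density $1/q+O(1/q^2)$. Therefore
$$\mathbb E\,n(\mathbf c)^2\ll\sum_{\ell',\ell''}R^2\Big(1+\frac{R^2}m\Big)\frac m{\ell^2\ell'\ell''}\ll\mu^2+2^{s'}\mu\ll\mu^2.$$
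By the Paley–Zygmund inequality, $n(\mathbf c)\gg\mu/\log R$ for a proportion $\gg(\log R)^{-2}$ of the pairs. This proves the first assertion.

Given $(\alpha,y_0,t)$, the element $\beta/(\ell\ell')$ is determined, and the coprimality condition then determines $\beta$. As $\alpha$ is primitive, this determines the lattice $\mathbb Z\alpha+\mathbb Zc'$, which has $O(1)$ bases in $\mathcal C_0$.

Given $(\alpha,y_0,\ell)$, the vector $(x,y)$ lies in the lattice defined by $\alpha\mid x-\theta y$ and $y_0\ell\mid y$. Its determinant is $N\alpha\,|y_0|\ell=R^{2+o(1)}H^6$. So its vectors of length $O(RH^3)$ have at most $R^{o(1)}$ slopes. ∎

Let $\mathcal C_1$ be the set of $\mathbf c$ that belong to a flag. For a flag we have $\mathfrak o/\alpha=\mathbb Z/N\alpha$. Writing $c'\in k+\alpha\mathfrak o$ with $k\in\mathbb Z$, we find
$$y\equiv k\,\sigma(\alpha^\#)\pmod{N\alpha}. \tag{3.3}$$
Since $0<|y|<N\alpha$, the element $c'$ is invertible modulo $\alpha$. So for each $\mathbf c\in\mathcal C_1$ we can fix $d_1,d_2\in\mathfrak o$ with $c_1d_2-c_2d_1=1$ and $|d_i|\ll H$.

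### 3.3. Parametrisation by a graph

A *circle* is a tuple $C=(\mathbf c,\lambda',\mathbf q,\omega)$, where:

- $\mathbf c\in\mathcal C_1$;
- $\lambda'=\prod_{q\in\mathcal P'}q^{e_q}$ with $1\le e_q\le|\mathcal P'|$;
- $\mathbf q=(q_1,\dots,q_j)\in\mathcal P^j$;
- $\omega\in\mathfrak o$ and $|\omega|\le\lambda_{\max}$.

Here $\lambda=\lambda'q_1\cdots q_j=M^{1+o(1)}$, and $\lambda_{\max}$ is its largest possible value. The set $\mathcal C$ of circles has $M^{4+o(1)}$ elements. For variables $A,B\in\mathfrak o$, put
$$g_i=c_i(A+\omega B)+\lambda d_iB,\qquad\beta_C=g_1\times g_2.$$

Let $J\subset\{1,\dots,j\}$ have $s$ elements. A *$J$-edge* is a circle together with a flag that has the same $\mathbf c$ and has $\ell=\prod_{i\in J}q_i$. Its label is $(q_i)_{i\in J}$. Its *plane* is $\Pi=(\alpha,y_0,\Lambda,\xi)$, where
$$\Lambda=\frac\lambda{\ell\ell'},\qquad\xi=\omega+\frac{\lambda d}\alpha,\qquad d=ad_1+bd_2.$$
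Its *marked plane* is $(\Pi,(q_i)_{i\notin J})$. Put
$$g_\Pi=\alpha(A+\xi B),\qquad y_\Pi=\frac{y_0N(g_\Pi)+\Lambda\,\sigma(B\alpha^\#g_\Pi^\#)}{N\alpha}. \tag{3.4}$$

**Lemma 3.2.** *Every edge has the following properties.*

1. *We have $g_\Pi\beta_C=\mathsf x-\theta\ell\ell'y_\Pi$, where $\mathsf x$ and $y_\Pi$ are integer polynomials in the coordinates of $(A,B)$. The polynomial $N(g_\Pi)N(\beta_C)y_\Pi$ is non-zero modulo every prime.*
2. *We have $\xi\equiv\omega\pmod{q_i}$ for all $i$. The class of $\xi$ modulo $\mathfrak o$ depends only on $(\alpha,y_0,\Lambda)$.*
3. *There are $\zeta_C,r_C\in L$ depending only on $C$, and $r_\Pi\in L$ depending only on $\Pi$, such that*
$$\xi-\zeta_C=\frac{r_C}{t-\theta}=\frac{r_\Pi}{(t-\theta)^\#}.$$
*At a prime $q\in\mathcal P$ not dividing $\lambda$, the element $\zeta_C$ is integral and $r_C$ is a unit.*

*Proof.* (1) Put
$$g=ag_1+bg_2=g_\Pi,\qquad g'=a'g_1+b'g_2. \tag{3.5}$$
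The map $(A,B)\mapsto(g,g')$ has determinant $\lambda$ over $\mathfrak o$, and $\alpha g'-c'g=\lambda B$. Substitution gives $\sigma(g'g^\#)=\ell\ell'y_\Pi$, so the identity follows from (2.1). Modulo $\lambda$ we have $\sigma(g'g^\#)\equiv yN(A+\omega B)$, so $y_\Pi$ has integer coefficients.

At $(A,B)=(1,0)$ the product in (1) equals $y_0N\alpha N\beta$, which is prime to $\lambda$. Modulo any other prime, we may take $g=1$ and $g'$ arbitrary. We then obtain a unit multiple of the form $yF(x,y)$.

(2) The congruences hold because $\alpha$ is prime to $\lambda$. We have $c'd\equiv-1\pmod\alpha$, so (3.3) gives $yd\equiv-\sigma(\alpha^\#)$. Hence $\lambda d\equiv-\Lambda\sigma(\alpha^\#)/y_0\pmod\alpha$.

(3) Put $\zeta_C=\omega+\lambda(y_1d_2-y_2d_1)/\beta^\#$. By (2.2), $\xi-\zeta_C=-\lambda y/(\alpha\beta^\#)$. Since $\alpha\beta=y(t-\theta)$, we may take $r_C=-\lambda\beta/\beta^\#$ and $r_\Pi=-\Lambda\alpha^\#/(y_0\alpha)$. ∎

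**Lemma 3.3.** *For each $J$ there is a set $\mathcal E_J$ of at least $j^{-2}D|\mathcal C|$ edges with the following properties. Each circle has at most $D$ edges in $\mathcal E_J$, and their slopes are distinct. Each marked plane that occurs has at least $R^{1-o(1)}$ edges, of which at most $R^{o(1)}$ have a given label or a given slope.*

*Proof.* At each circle having at least $D$ $J$-edges, keep exactly $D$ of them. By Lemma 3.1 this gives $\gg D|\mathcal C|/j$ edges. Slopes at a circle are distinct because $(a,b)\mapsto(x,y)$ is invertible.

We now count marked planes. There are $O(R^3H^3)$ choices of $\alpha$, at most $H^3R^{-2+o(1)}$ of $y_0$, and $|\mathcal P|^{j-s}$ of the list. The number of values of $\lambda'/\ell'$ is at most three times that of $\lambda'$. By Lemma 3.2(2), there remain $O(\lambda_{\max}^3)$ choices of $\xi$. The total is at most $|\mathcal C|R^{o(1)}$.

Delete the marked planes whose degree is less than half the average. This removes at most half of the edges. An edge is determined by its marked plane, its flag and the order of its label. Since $s!=R^{o(1)}$, Lemma 3.1 gives the last assertion. ∎

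### 3.4. The weights

Apply Lemma 2.3 to $\mathcal N_1,\mathcal N_2,\mathcal N_3$ with $Q=Q_6,Q_{10},Q_2$ respectively. Call the resulting functions $f_1,f_2,f_3$. Let $\mathcal A_k$ be the set of $\pi_q$ with $q\in(Q_k,2Q_k]$ admissible. Put
$$u_1(g)=\sum_{\pi\in\mathcal A_2}f_1(g/\pi),\qquad u_2(\beta)=\sum_{\pi\in\mathcal A_{11}}f_2(\beta/\pi),$$
$$\mathbf v_C=u_2(\beta_C),\qquad\mathbf w_\Pi=u_1(g_\Pi)f_3(y_\Pi).$$
A superscript $\sharp$ means that every $f_i$ is replaced by $f_i^\sharp$.

Fix a smooth $W\ge0$ on $L\otimes\mathbb R$, supported in $|a|\le\delta$, with $W(0)>0$. Give $(A,B)\in\mathfrak o^2$ the probability measure proportional to
$$W(A/X-1)\,W(M^{100}B/X).$$
We regard $\mathbf v_C$ and $\mathbf w_\Pi$ as vectors in the corresponding real $L^2$ space. On the support of the measure,
$$\frac{g_\Pi}{RHX}=1+O(\delta),\qquad\frac{\beta_C}{(HX)^2}=x_\infty-\theta y_\infty+O(\delta),\qquad\frac{y_\Pi}{y_0X^3}=1+O(\delta). \tag{3.6}$$
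So the conditions at $\infty$ in the $f_i^\sharp$ hold automatically. By Lemma 2.2, applied in the variables (3.5), every fixed moment of each of these weights is at most $j^{O(1)}$.

Theorem 1.1 will follow from three propositions. The first concerns only the graph.

**Proposition 3.4.** *Let $v_C,w_\Pi$ be vectors of norm at most $j^{O(1)}$ in a real Hilbert space. Suppose that $\langle v_C,w_\Pi\rangle\ge j^{-O(1)}$ for every edge. Then some unit vector $f$ satisfies $\sum_\Pi\langle f,w_\Pi\rangle^2\ge M^{7/2-o(1)}$.*

**Proposition 3.5.** *Every unit vector $f$ satisfies $\sum_\Pi\langle f,\mathbf w_\Pi-\mathbf w_\Pi^\sharp\rangle^2\le M^{3+o(1)}$.*

**Proposition 3.6.** *Every edge satisfies $\langle\mathbf v_C,\mathbf w_\Pi^\sharp\rangle\ge j^{-O(1)}$.*

## 4. Proof of Propositions 3.4–3.6 and of Theorem 1.1

### 4.1. Expansion

For a function $w$ on the marked planes of $\mathcal E_J$, let $T_Jw(C)$ be $1/D$ times the sum of $w$ over the edges at $C$. Give $\mathcal C$ the uniform probability measure, and give each marked plane the mass $\deg/(D|\mathcal C|)$. The adjoint $T_J^*$ then averages over the edges at a marked plane. Put
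$$\mathsf P_J=(T_JT_J^*)^2,\qquad\mathsf P=\mathbb E_J\,\mathsf P_J.$$
These matrices are symmetric and positive semidefinite. Their entries are non-negative and their row sums are at most $1$.

The $i$-th *mark* of a circle is $(q_i,\ \omega\bmod q_i)$. It has at most $(2Z)^4$ possible values. By Lemma 3.2(2), if $\mathsf P_J(C,C')\ne0$ then $C$ and $C'$ have the same marks outside $J$. We show that the marks in $J$ are well spread.

**Lemma 4.1.** *Fix $\varepsilon>0$. Let $\mathcal S$ be a set of at most $R^{4-\varepsilon}$ strings of marks indexed by $J$. For each circle $C$, the sum of $\mathsf P_J(C,C')$ over the $C'$ whose marks on $J$ lie in $\mathcal S$ is at most $R^{-\varepsilon/16+o(1)}$.*

*Proof.* We are summing the weights of paths $C,\Pi_1,C_1,\Pi_2,C'$. Let $t_1,t_2,t_3$ be the slopes of the first three edges. Put $\phi_i=t_i-\theta$ and $F_i=F(t_i,1)$. By Lemma 3.2(3), the last coordinate of $\Pi_2$ is
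$$\xi=\zeta_C+r_C\,\Xi(t_1,t_2,t_3),\qquad\Xi=\frac1{\phi_1}+\frac{F_1}{F_2\phi_1^2}\Big(\frac{\phi_2^2}{\phi_3}-\phi_2\Big).$$

The Jacobian of $\Xi$ is not identically zero. To see this, put $h=t_1-t_2$ and $F_2'=dF_2/dt_2$, and differentiate with respect to $1/t_3$, $t_2$, $t_1$ at $1/t_3=0$. After multiplication by $\phi_1^2$, the three derivatives are non-zero scalar multiples of
$$\phi_2^2,\qquad F_2-F_2'\phi_2,\qquad F_2-(F_2'+h^2)\phi_2-2h\phi_2^2.$$
These are linearly independent for rational $t_1\ne t_2$.

The marks of $C'$ on $J$ are the pairs $(q_i,\xi\bmod q_i)$, where $\mathbf q=(q_i)_{i\in J}$ is the label of the last edge. By Lemma 3.3, each label has weight at most $R^{-1+o(1)}$. At the cost of a factor $R^{o(1)}$, we may therefore take $\mathbf q$ uniform in $\mathcal P^s$ and independent of the first three edges.

At any vertex, each slope has weight at most $R^{-1+o(1)}$. Two distinct slopes have height $R^{O(1)}$, so they agree in $\mathbb P^1(\mathbb F_q)$ for only $O(s)$ primes $q\in\mathcal P$. As in Gallagher's larger sieve, two independent steps from a vertex therefore have slopes congruent modulo all the $q_i$ with expected weight at most
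$$R^{-1+o(1)}+\big(O(s)/|\mathcal P|\big)^s=R^{-1+o(1)}.$$
Call a step *heavy* if the class of its slope modulo $\mathbf q$ has weight greater than $R^{-1+\varepsilon/16}$ at its starting vertex. By Markov's inequality, the paths with a heavy step have total weight at most $R^{-\varepsilon/16+o(1)}$. Among the other paths, each value of $(\mathbf q;\ t_1,t_2,t_3\bmod\mathbf q)$ has weight at most $R^{-4+3\varepsilon/16+o(1)}$.

It remains to count the values that can lead to $\mathcal S$. Call $i\in J$ *degenerate* if $q_i$ divides the $\lambda$ of $C$, or if, modulo $q_i$, some $t_k$ is infinite, some $F_k$ vanishes, or the Jacobian of $\Xi$ vanishes. A degenerate index has at most $O(jZ^3)=Z^{3+o(1)}$ possible values. So at most $R^{4-\varepsilon/4+o(1)}$ tuples have $\varepsilon s/4$ or more degenerate indices.

At a non-degenerate index, the mark determines $(t_1,t_2,t_3)\bmod q_i$ up to $O(1)$ choices, by Bézout's theorem. The remaining tuples that lead to $\mathcal S$ thus number at most
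$$|\mathcal S|\,O(1)^sZ^{3\varepsilon s/4}\le R^{4-\varepsilon/4+o(1)}.$$
Multiplying these counts by the maximal weight proves the lemma. ∎

**Lemma 4.2.** *If $\varphi$ is supported on a set $\Omega$ of at most $M^{7/2}$ circles, then $\|\mathsf P\varphi\|_2\le Z^{-\kappa}\|\varphi\|_2$.*

*Proof.* Give $\Omega$ the uniform distribution. For $C\in\Omega$, let $p_i(C)$ be the conditional probability of its $i$-th mark, given its earlier marks. Then $\prod_ip_i(C)\ge1/|\Omega|\ge Z^{-7j/2}$. Hence
$$I(C)=\{i:\ p_i(C)\ge Z^{-15/4}\}$$
has at least $j/15$ elements. Let $\Omega_J$ be the set of $C\in\Omega$ with $|I(C)\cap J|\ge s/30$. By Hoeffding's inequality, each $C\in\Omega$ lies in $\Omega_J$ for all but a proportion $Z^{-\kappa}$ of the sets $J$.

Fix the marks outside $J$. We count the strings on $J$ that occur in $\Omega_J$ by choosing $I(C)\cap J$ and then revealing the marks in increasing order. At an index of $I(C)$ there are at most $Z^{15/4}$ choices. So the number of strings is at most
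$$2^s(2Z)^{4s}Z^{-s/120}\le R^{4-1/200}.$$
By Lemma 4.1, the matrix $\mathsf P_J1_{\Omega_J}$ has row sums at most $R^{-\kappa}$. Its column sums are at most $1$, so its norm is at most $R^{-\kappa/2}$. Thus
$$\|\mathsf P\varphi\|_2\le R^{-\kappa/2}\|\varphi\|_2+\mathbb E_J\|1_{\Omega\setminus\Omega_J}\varphi\|_2\ll Z^{-\kappa/2}\|\varphi\|_2.\qquad∎$$

*Proof of Proposition 3.4.* Use counting measure on $\mathcal C$ for the moment. Let $\varphi\ge0$ have sum at most $1$. Splitting $\varphi$ at height $M^{-7/2}$, we obtain
$$\|\mathsf P\varphi\|_2\le Z^{-\kappa}\|\varphi\|_2+M^{-7/4}.$$
Iterate this $k=\lceil2j/\kappa\rceil$ times, starting from a point mass, and sum over the starting circles. This gives
$$\operatorname{tr}\mathsf P^{2k}\ll|\mathcal C|M^{-7/2}. \tag{4.1}$$

Return to the normalised measures, and let the operators act on vector-valued functions. Put $\tilde v=\mathbb E_JT_Jw$. The hypothesis and Lemma 3.3 give $\langle v,\tilde v\rangle\ge j^{-O(1)}$, so $j^{-O(1)}\le\|\tilde v\|\le j^{O(1)}$. Moreover,
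$$\|\tilde v\|^2\le j^{O(1)}\,\mathbb E_J\|T_J^*\tilde v\|,\qquad\|T_J^*\tilde v\|^2\le\|\tilde v\|\,\|T_JT_J^*\tilde v\|.$$
Hence $\langle\tilde v,\mathsf P\tilde v\rangle\ge j^{-O(1)}$. By Jensen's inequality, $\langle\tilde v,\mathsf P^{2k}\tilde v\rangle\ge j^{-O(j)}=M^{-o(1)}$.

On the other hand, expansion in eigenfunctions of $\mathsf P$ gives
$$\langle\tilde v,\mathsf P^{2k}\tilde v\rangle\le\operatorname{tr}\mathsf P^{2k}\cdot\max_{\|f\|=1}\mathbb E_C\langle f,\tilde v_C\rangle^2.$$
By (4.1), some unit vector $f$ has $\sum_C\langle f,\tilde v_C\rangle^2\ge M^{7/2-o(1)}$. Each plane belongs to at most $j!\,R^{O(1)}=M^{o(1)}$ edges of $\mathcal E_J$. The proposition now follows by Cauchy–Schwarz. ∎

### 4.2. Orthogonality

Write $\mathbf w_\Pi-\mathbf w_\Pi^\sharp=w'_\Pi+w''_\Pi$, where
$$w'_\Pi=(u_1-u_1^\sharp)(g_\Pi)\,f_3^\sharp(y_\Pi),\qquad w''_\Pi=u_1(g_\Pi)\,f_3^\flat(y_\Pi).$$

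**Lemma 4.3.** *If $\Pi$ and $\Pi'$ have different values of $\xi$, then $\langle w'_\Pi,w'_{\Pi'}\rangle\ll M^{-5}$.*

*Proof.* Apply Lemma 2.1 with $U=j^3$ to $f_3^\sharp(y_\Pi)f_3^\sharp(y_{\Pi'})$. Up to a negligible error, this product becomes a sum of $Q_5^{O(1)}$ bounded functions of period at most $Q_5^{O(1)}$.

The map $(A,B)\mapsto(g_\Pi,g_{\Pi'})$ is injective and has coefficients at most $M^{O(1)}$. In the new variables, the measure is given by a smooth weight and a congruence condition, both with parameters $M^{O(1)}$. Fix $g_{\Pi'}$ and $\pi\in\mathcal A_2$, and sum $f_1^\flat(g_\Pi/\pi)$ by Lemma 2.3(2). The total is $\ll Q_5^{O(1)}Q_6^{-\kappa}$. ∎

**Lemma 4.4.** *If $\Pi$ and $\Pi'$ have the same $(\alpha,y_0,\xi)$ and $\Lambda\ne\Lambda'$, then $\langle w''_\Pi,w''_{\Pi'}\rangle\ll M^{-5}$.*

*Proof.* **Poisson summation.** Put $g=g_\Pi=g_{\Pi'}$, $n=Ng$ and $h=\alpha g$. If $u_1(g)\ne0$, then $Nh$ is squarefree, so $\mathfrak o/h=\mathbb Z/Nh$. Let
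$$\varphi(k)=f_3^\flat(k/N\alpha)\,\Phi\big(k/(y_0X^3N\alpha)\big),$$
where $\Phi$ is a fixed smooth cutoff equal to $1$ on the range given by (3.6).

Replacing $W(A/X-1)$ by $W(g/(\alpha X)-1)$ costs $O(M^{-90})$. For fixed $g$, the sum over $B$ is then
$$\Sigma(g)=\sum_{B\in\mathfrak o}W(M^{100}B/X)\,\varphi\big(y_0n+\Lambda\sigma(Bh^\#)\big)\,\varphi\big(y_0n+\Lambda'\sigma(Bh^\#)\big).$$
We have dropped the condition $A\in\mathfrak o$. It selects one class of $B$ modulo $\alpha$, and this is the only class on which $N\alpha$ divides the arguments of $\varphi$.

The map $B\mapsto m=\sigma(Bh^\#)$ induces an isomorphism of groups $\mathfrak o/h\to\mathbb Z/Nh$. The support of $W$ forces $|m|<Nh/2$, and so does the support of $\varphi$. We may therefore fix $m$ and apply Poisson summation to the corresponding class of $B$ modulo $h$. This gives
$$\Sigma(g)=\sum_{\epsilon\in\mathfrak o}c_\epsilon(g)\sum_m\varphi(y_0n+\Lambda m)\,\varphi(y_0n+\Lambda'm)\,e\Big(\frac{mk_\epsilon}{Nh}\Big).$$
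Here $k_\epsilon$ is an integer congruent to $\epsilon$ modulo $h$, and $c_\epsilon(g)\ll_i(1+|\epsilon|/M^{101})^{-i}$ for every $i$. We may assume $|\epsilon|\le M^{102}$.

Put $\varphi_1(k)=\varphi(k/\Lambda')$, $\varphi_2(k)=\varphi(k/\Lambda)$, $\Delta=(\Lambda-\Lambda')y_0$ and
$$\Gamma(l,\psi)=\sum_k\varphi_1(k)\varphi_2(k+l)e(k\psi).$$
Set $k=\Lambda'(y_0n+\Lambda m)$ and detect its class modulo $\Lambda\Lambda'$ by additive characters. The inner sum above is then at most $|\Gamma(\Delta n,\psi_g)|$ for some $\psi_g$ with
$$\Lambda\Lambda'\psi_g\equiv k_\epsilon/Nh\pmod1. \tag{4.2}$$
For some $Y=X^3M^{O(1)}$, the $\varphi_i$ are supported in $[-Y,Y]$ and satisfy $\|\varphi_i\|_2^2\le Y$. By Lemma 2.3(3), $\|\hat\varphi_i\|_\infty\le YQ_2^{-\kappa_0}$ for a fixed $\kappa_0\in(0,1/2)$.

The relevant $g$ are of the form $\pi g_0$, with $\pi\in\mathcal A_2$. Here $g_0\in\mathcal V_1$ is $Q_6$-rough, has squarefree norm, and has size $RHXQ_2^{-1/3}$. Take $\pi$ and $g_0$ independent and uniform. By Cauchy–Schwarz, and since $M^{O(1)}=Q_2^{o(1)}$, it suffices to prove for each $\epsilon$ that
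$$\eta:=Y^{-2}\,\mathbb E\,|\Gamma(\Delta n,\psi_g)|^2\ll Q_2^{-\kappa}. \tag{4.3}$$
We discard the $g_0$ whose norm is shared by more than $Q_2^{\kappa_0}$ others. They form a proportion at most $j^{O(1)}Q_2^{-\kappa_0}$. Each value of $n$ now has probability at most $Q_2^{\kappa_0}X^{-3}$.

**The case $\epsilon\in\mathbb Z$.** By (4.2), all the $\psi_g$ lie in $M^{O(1)}$ intervals of length $1/Y$. For each $\psi$, Parseval's identity gives $\sum_l|\Gamma(l,\psi)|^2\le Y^3Q_2^{-2\kappa_0}$. The same bound holds, up to a constant, for $Y^{-1}\partial_\psi\Gamma$. It therefore holds with the supremum over such an interval taken inside the sum. This proves (4.3).

**The case $\epsilon\notin\mathbb Z$.** The operators $\varphi(k)\mapsto e(k\psi)\varphi(k+l)$, tensored with their complex conjugates, form a unitary representation of the abelian group $\mathbb Z\times\mathbb R/\mathbb Z$. Let $\mathfrak m$ be the spectral measure of $\varphi_2\otimes\varphi_2$. It has mass at most $Y^2$.

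Let $\mu$ be the law of $\mathbf x=(\Delta n,\psi_g)$, and let $\mu_{g_0}$ be its law given $g_0$. Cauchy–Schwarz gives $\int|\hat\mu|^2d\mathfrak m\ge\eta^2Y^2$, and then
$$\int|\hat\mu|^2\,\mathbb E_{g_0}|\hat\mu_{g_0}|^2\,d\mathfrak m\ge\int|\hat\mu|^4d\mathfrak m\ge\eta^4Y^2.$$
The left side equals $\mathbb E|\Gamma_0(\mathbf x_1-\mathbf x_2+\mathbf x_3-\mathbf x_4)|^2$. Here $\Gamma_0$ is $\Gamma$ with $\varphi_1$ replaced by $\varphi_2$, and the $\mathbf x_i$ are independent except that $\mathbf x_3$ and $\mathbf x_4$ share $g_0$.

Divide $\mathbb Z\times\mathbb R/\mathbb Z$ into cells $\{l\}\times I$ with $|I|\asymp1/Y$. By the large sieve inequality, the suprema of $|\Gamma_0|^2$ on the cells have sum $\ll Y\|\varphi_2\|_2^4\le Y^3$. Hence
$$\eta^4\ll Y\max_{\rm cells}\ \mathbb P(\mathbf x_1-\mathbf x_2+\mathbf x_3-\mathbf x_4\in\text{cell}). \tag{4.4}$$

Fix a cell, $\mathbf x_2$ and the shared $g_0$. Write $q_i=N\pi_i$, and fix $d=q_3-q_4$. The first coordinate then determines $n_1$. We claim that, if $d\ne0$ and $\mathbf x_1$ is given, at most one pair $(q_3,q_4)$ is possible.

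Suppose that $(q_5,q_6)$ is a second pair. Put $h_0=\alpha g_0$, let $k_0$ be an integer congruent to $\epsilon$ modulo $h_0$, and put $\vartheta_i=\Lambda\Lambda'\psi_{\pi_ig_0}$. Modulo $1$, we have
$$\vartheta_3-\vartheta_4-\vartheta_5+\vartheta_6=O(M^3/Y),\qquad q_i\vartheta_i\equiv k_0/Nh_0.$$
Multiply the first relation by $q_3q_4q_5q_6$. We obtain $m_1k_0\equiv m_2\pmod{Nh_0}$, where
$$m_1=d\,(q_3q_4-q_5q_6)\ne0,\qquad|m_1|,|m_2|\le Q_2^{O(1)}.$$
So $h_0$ divides $m_1\epsilon-m_2$. This element is non-zero and has norm at most $Q_2^{O(1)}<Nh_0$, a contradiction. The claim follows.

There are $O(Q_2)$ values of $d$, and $d=0$ accounts for $|\mathcal A_2|$ pairs. So the probability in (4.4) is
$$\ll Q_2|\mathcal A_2|^{-2}Q_2^{\kappa_0}X^{-3}\ll Q_2^{-1/2}X^{-3}.$$
This proves (4.3). ∎

*Proof of Proposition 3.5.* There are at most $M^{3+o(1)}$ triples $(\alpha,y_0,\xi)$, and at most $M^{1+o(1)}$ planes have a given $\xi$. By Lemma 4.3, the Gram matrix of the $w'_\Pi$ has absolute row sums, and hence norm, at most $M^{1+o(1)}$. By Lemma 4.4, the Gram matrix of the $w''_\Pi$ with given $(\alpha,y_0,\xi)$ has norm at most $j^{O(1)}$. Summing over the triples completes the proof. ∎

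### 4.3. The main term

Fix an edge, and let $\mathbf g=(g,g')$ be as in (3.5). We first record two facts.

An element $\beta$ of content $d$ comes from $O(\sum_{m\mid d}m)$ pairs $(A,B)$ in the support of the measure. Indeed, $(g_1,g_2)$ is a basis of a sublattice of index $d$ in $\beta^\perp=\{c\in\mathfrak o:\sigma(c\beta)=0\}$, and each sublattice has $O(1)$ bases of the required shape. So the density of $\beta_C$, relative to the uniform measure on elements of its size, has mean square at most $M^{O(1)}$. By (2.3),
$$\mathbb P\big(p^2\mid N\beta_C\text{ for some }p>Q_{10}\big)\ll Q_{10}^{-1/5}. \tag{4.5}$$

Secondly, for $p\notin S$,
$$\text{if }p\,\|\,Ng,\text{ then }N(g\times g')\text{ is a non-zero polynomial in }g'\text{ modulo }p. \tag{4.6}$$
To see this, use the three embeddings into $\overline{\mathbb F}_p$ as coordinates. Then $g$ has only one zero coordinate, and $\times$ is the usual cross product up to non-zero constants.

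*Proof of Proposition 3.6.* **The local models.** We show that
$$\langle\mathbf v_C^\sharp,\mathbf w_\Pi^\sharp\rangle\ge j^{-O(1)}. \tag{4.7}$$
Fix $\pi_q\in\mathcal A_2$ and $\pi_{q'}\in\mathcal A_{11}$. At every prime not dividing $\lambda$, the pair $\mathbf g$ is equidistributed.

At $p\in S$, the conditions define a fixed open set of pairs $\mathbf g$. It is non-empty, since we may take $g=1$ and $1\times g'=x_p-\theta y_p$. The conditions at $q$ and $q'$ have density $\gg1/(qq')$, where we use (4.6) at $q$. At any other $p\le Q_{10}$, they have density at least $1-12/p$, by Lemma 3.2(1).

Apply Lemma 2.1 with $U=j$ in each permitted class at $S$, $q$ and $q'$. The pair $(q,q')$ contributes at least $j^{-O(1)}/(qq')$. Summing over $q$ and $q'$ gives (4.7).

**Reduction to a bilinear sum.** It remains to show that $\langle\mathbf v_C-\mathbf v_C^\sharp,\mathbf w_\Pi^\sharp\rangle\ll M^{-1}$. An imprimitive element in the support of $f_2^\flat$ is divisible by a prime above $Q_{10}$. By (4.5), we may restrict $f_2^\flat$ to primitive elements.

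Expand $\mathbf w_\Pi^\sharp$ by Lemma 2.1 with $U=j^3$. It then suffices to bound each of $Q_9^{O(1)}$ sums
$$\sum_{\beta_0\text{ primitive}}f_2^\flat(\beta_0)\sum_{\pi\in\mathcal A_{11}}r_\pi(\beta_0),\qquad r_\pi(\beta_0)=\sum_{g\times g'=\pi\beta_0}\Phi(\mathbf g/X)\Psi(\mathbf g), \tag{4.8}$$
by $X^6Q_{10}^{-\kappa}$. Here $\Phi$ is our smooth weight, written in the variables $\mathbf g$. The function $\Psi$ is bounded and has period $m\le Q_9^{O(1)}$. The element $\beta_0$ has size $G^2$, where $G=HXQ_{11}^{-1/6}$.

Let $\mathbf e=(e_1,e_2)$ be a reduced basis of $\beta_0^\perp$ with $e_1\times e_2=\beta_0$, and put $q=N\pi$. By (2.1), $g\times g'=\pi\beta_0$ holds exactly when $\pi\mathbf g=\gamma\mathbf e$ for an integer matrix $\gamma$ of determinant $q$. Thus
$$r_\pi(\beta_0)=\sum_{\det\gamma=q}\Phi\Big(\frac{\gamma\mathbf e}{\pi X}\Big)\Psi(\pi^{-1}\gamma\mathbf e)\,1_{\pi\mid\gamma\mathbf e}, \tag{4.9}$$
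where $\pi^{-1}$ is taken modulo $m$.

If $\pi\nmid\mathbf e$, only one sublattice of index $q$ contributes. If $\pi\mid\mathbf e$, all $q+1$ may contribute, but then $\pi^\#\mid\beta_0$, which has density $q^{-2}$. So $r_\pi$ has mean square at most $M^{O(1)}$.

The $\beta_0$ with $|\mathbf e|>Q_{10}G$ are orthogonal to some $c\ne0$ with $|c|\ll G/Q_{10}$. Their number is $\ll\sum_cG^4/|c|\ll G^6Q_{10}^{-2}$. We discard them by Cauchy–Schwarz. For the others, only $\|\gamma\|\le Q_{10}^2\sqrt q$ contributes to (4.9).

**Removing the divisibility condition.** We use a variance argument of Turán–Kubilius type. Let $\Delta_\pi(\mathbf e)$ be (4.9) with $1_{\pi\mid\gamma\mathbf e}$ replaced by $1_{\pi\mid\gamma\mathbf e}-1/q$. For fixed $\gamma$, this last factor has mean zero as $\mathbf e$ varies modulo $q$.

Sum $|\sum_\pi\Delta_\pi(\mathbf e)|^2$ over all $\mathbf e\in\mathfrak o^2$ with $|\mathbf e|\le Q_{10}G$. By the Chinese remainder theorem, the terms with $\pi\ne\pi'$ contribute at most $G^5Q_{11}^{O(1)}$. By the preceding count of sublattices, the diagonal terms contribute at most $G^6Q_{10}^{O(1)}Q_{11}$. So replacing the indicator in (4.9) by $1/q$ changes (4.8) by at most $X^6Q_{11}^{-1/3}$.

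Now apply Lemma 2.4. Its main term is invariant under the action of $\mathrm{SL}_2(\mathbb R)\times\mathrm{SL}_2(\mathbb Z/m)$ on $\mathbf e$. Two real pairs with the same non-zero cross product are equivalent under $\mathrm{SL}_2(\mathbb R)$. The same is true modulo $m$ when the cross product is primitive. Hence the modified sum (4.9) equals
$$\Phi_\pi(\beta_0/G^2)\,\Psi_\pi(\beta_0)+O(Q_{11}^{-\kappa}).$$
Here $\Psi_\pi$ is bounded and has period $m$. The function $\Phi_\pi$ is supported in a fixed compact subset of $(L\otimes\mathbb R)^\times$, and its supremum and Lipschitz constant are at most $M^{O(1)}$.

Restore the discarded and the imprimitive $\beta_0$, at a cost $O(X^6Q_{10}^{-\kappa})$. Lemma 2.3(2) then gives the required bound for (4.8). ∎

### 4.4. Conclusion

*Proof of Theorem 1.1.* Suppose that (3.1) has no solution. Take any edge, and a pair $(A,B)$ in the support of the measure with $\mathbf v_C\mathbf w_\Pi\ne0$. Write $g_\Pi\beta_C=\mathsf x-\theta\mathsf y$.

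Then $\mathsf x-\theta\mathsf y\in\mathcal N_2$ and $\mathsf y=\ell\ell'y_\Pi\in\mathcal N_3$. The real condition in (3.1) holds by (3.6). Both $\mathsf y$ and $Ng_\Pi$ are squarefree outside $S$. So either the event in (4.5) occurs, or $N\beta_C$ and $Ng_\Pi$ have a common prime factor.

For fixed $g_\Pi$ with $u_1(g_\Pi)\ne0$, its norm has at most $j^{O(1)}$ prime factors, all greater than $Q_2$. The law of $\mathbf g$ is at most $M^{O(1)}$ times the uniform law on a box. By (4.6), the second event has probability at most $M^{O(1)}/Q_2$. Hölder's inequality now gives $\langle\mathbf v_C,\mathbf w_\Pi\rangle\le M^{-1}$.

By Proposition 3.6, every edge therefore satisfies $\langle\mathbf v_C,\mathbf w_\Pi^\sharp-\mathbf w_\Pi\rangle\ge j^{-O(1)}$. Propositions 3.4 and 3.5 then give
$$M^{7/2-o(1)}\le M^{3+o(1)},$$
which is false for large $j$. ∎

## 5. Geometric interpretation

We use the following observation at the real place. On the identity component of $(E\otimes\mathbb R)^\times$, the kernel $T^0$ of $N_{E/L}$ is connected, as one checks at each infinite place of $L$. The same holds for $K/\mathbb Q$.

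### 5.1. Universal torsors

*Proof of Theorem 1.2.* After scaling $t$, we may assume that a root $\theta$ of $P$ is integral. Put $E=L\otimes K$ and $n=[K:\mathbb Q]$. By [DSW, Propositions 1 and 2, Lemma 1], it suffices to prove the Hasse principle and weak approximation for the varieties
$$t-\theta=\rho\,N_{E/L}(z),\qquad z\text{ invertible},\qquad\rho\in L^\times.$$
Every universal torsor of the affine hypersurface has a dense open subset of this form.

Let $(t_v,z_v)$ be local points, and let $S$ be large. Apply Theorem 1.1 with $\rho'=1$ and local solutions $(t_v,1,z_v,1)$. Then $(t,z_1)=(x/y,z/z')$ is a rational point, close to the given points at the primes of $S$. Moreover $t$ is close to $t_\infty$, and $z_1$ lies in the component of $z_\infty$.

Choose a real $\tilde z$ close to $z_\infty$ with $\rho N_{E/L}(\tilde z)=t-\theta$. Then $\tilde z/z_1\in T^0$, so $\tilde z/z_1=\zeta^n$ for some $\zeta\in T^0$. Choose $\zeta_1\in E^\times$ close to $\zeta$ at $\infty$ and close to $1$ at the primes of $S$. The point $(t,\ z_1\zeta_1^n/N_{E/L}(\zeta_1))$ gives the required approximation. ∎

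### 5.2. Fibrations

We recall the criterion of Harpaz, Wei and Wittenberg [HWW, §§3–4]. Let $\mathcal M$ be a finite set of closed points of $\mathbb A^1_{\mathbb Q}$. For $m\in\mathcal M$, let $a_m\in\mathbb Q(m)$ be its coordinate, let $L_m$ be a non-zero étale $\mathbb Q(m)$-algebra, and let $b_m\in\mathbb Q(m)^\times$. Let $\mathcal W$ be the variety
$$\lambda-a_m\mu=b_mN_{L_m/\mathbb Q(m)}(z_m)\qquad(m\in\mathcal M),$$
where $(\lambda,\mu)\ne(0,0)$ and each $z_m$ has at most one vanishing geometric coordinate. It maps to $\mathbb P^1$ by $(\lambda:\mu)$.

Their Conjecture $\mathrm F_+$ asserts that every adelic point of $\mathcal W$ can be approximated by adelic points of smooth rational fibres $\mathcal W_c$ that are orthogonal to certain Brauer classes. They prove in [HWW, §4] that this conjecture, for all parameters with a given $\mathcal M$, implies the fibration statement of Theorem 1.3 for fibrations that are split outside $\mathcal M$.

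*Proof of Theorem 1.3.* After a change of coordinate, $\mathcal M$ consists of a cubic point $a_1$ and a rational point $a_2$. Put $y=\lambda-a_2\mu$ and $x=k\mu$, where the positive integer $k$ makes $\theta=k/(a_1-a_2)$ integral. The equations of $\mathcal W$ then take the form (1.1).

Take an adelic point of $\mathcal W$ and a large set $S$. After a small perturbation, its components at $S$ satisfy (H2). Theorem 1.1 gives a rational point $w$, lying on a smooth fibre $\mathcal W_c$, that approximates it at the primes of $S$.

By part (3) of that theorem, $w$ is an integral point of $\mathcal W$ at each $p\notin S$. Indeed $(x,y)\not\equiv(0,0)\pmod p$, and the absolute norms of $z$ and $z'$ have $p$-adic valuation at most $1$.

By part (2), a positive multiple of $(x,y)$ is close to $(x_\infty,y_\infty)$. So $\mathcal W_c(\mathbb R)$ contains a point $w'$ close to the given real point. By the observation at the start of this section, $w$ and $w'$ lie in the same connected component of $\mathcal W_c(\mathbb R)$.

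Replace the real component of $w$ by $w'$. This does not change the value of any Brauer class of $\mathcal W_c$. We obtain an adelic point that is orthogonal to all of $\operatorname{Br}(\mathcal W_c)$ and close to the given point. This proves Conjecture $\mathrm F_+$ for $\mathcal M$, and hence the theorem. ∎

## References

[ABS] S. Arora, B. Barak and D. Steurer, *Subexponential algorithms for unique games and related problems*, J. ACM **62** (2015).

[AW] N. Achenjang and K. Woo, *Prime values of linear forms and a quadratic form: one proof and two arithmetic applications*, arXiv:2611.16062.

[BH] T. D. Browning and D. R. Heath-Brown, *Quadratic polynomials represented by norm forms*, Geom. Funct. Anal. **22** (2012).

[BM] T. D. Browning and L. Matthiesen, *Norm forms for arbitrary number fields as products of linear polynomials*, Ann. Sci. Éc. Norm. Supér. **50** (2017).

[BS] T. D. Browning and D. Schindler, *Strong approximation and a conjecture of Harpaz and Wittenberg*, Int. Math. Res. Not. (2019).

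[COU] L. Clozel, H. Oh and E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. **144** (2001).

[CS] J.-L. Colliot-Thélène and P. Salberger, *Arithmetic on some singular cubic hypersurfaces*, Proc. London Math. Soc. **58** (1989).

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc and P. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces I, II*, J. reine angew. Math. **373**, **374** (1987).

[DSW] U. Derenthal, A. Smeets and D. Wei, *Universal torsors and values of quadratic polynomials represented by norms*, Math. Ann. **361** (2015); arXiv:1202.3567.

[GT] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. **175** (2012).

[HB] D. R. Heath-Brown, *Primes represented by $x^3+2y^3$*, Acta Math. **186** (2001).

[HW] Y. Harpaz and O. Wittenberg, *On the fibration method for zero-cycles and rational points*, Ann. of Math. **183** (2016).

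[HWW] Y. Harpaz, D. Wei and O. Wittenberg, *Rational points on fibrations with few non-split fibres*, J. reine angew. Math. **791** (2022); arXiv:2109.03547.

[I] A. J. Irving, *Cubic polynomials represented by norm forms*, J. reine angew. Math. **723** (2017).

[La] A. Lartaux, *Sur le nombre d'idéaux dont la norme est la valeur d'une forme binaire de degré 3*, arXiv preprint (2021).

[Ld] B. Landreau, *A new proof of a theorem of van der Corput*, Bull. London Math. Soc. **21** (1989).

[Ma] L. Matthiesen, *On the square-free representation function of a norm form and nilsequences*, J. Inst. Math. Jussieu **17** (2018).

[Sh] A. Shute, *Polynomials represented by norm forms via the beta sieve*, arXiv:2209.08949.

[W] M. N. Walsh, *Shifted convolutions of divisor functions*, arXiv:2610.40439.
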